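# Regularized Trust Region Methods for Optimal Diagonal Preconditioning with Square-Root Operation Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa^*$ be the smallest condition number that diagonal scaling can give a matrix. We show that, for every fixed $\epsilon>0$, a scaling with condition number at most $(1+\epsilon)\kappa^*$ can be found with $\widetilde O(\sqrt{\kappa^*})$ matrix-vector products, with high probability. Up to logarithmic factors, this is the cost of one conjugate gradient solve with the best scaling known in advance. The result covers the symmetric scaling of a positive definite matrix and the row scaling of a tall matrix. In both cases it improves the $\widetilde O((\kappa^*)^{3/2})$ bound of Jambulapati, Li, Musco, Shiragur, Sidford and Tian, and answers their question of whether the exponent $1/2$ is attainable. For symmetric scaling we prove that this exponent is optimal. The methods also handle two-sided scaling of nonsymmetric matrices, and they solve mixed packing-covering semidefinite programs with a square-root dependence on the covering width.

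## 1 Introduction

We study the problem of finding the best diagonal preconditioner:
$$
\kappa^*=\inf_S\ \operatorname{cond}(S),\qquad \operatorname{cond}(S)=\lambda_{\max}(S)/\lambda_{\min}(S).
$$
With $D,D_1,D_2$ denoting positive diagonal matrices, $S$ ranges over one of three families.

- *Outer scaling:* $S=DKD$, for a given positive definite $K\in\mathbb R^{n\times n}$.
- *Inner scaling:* $S=A^\top D^2A$, for a given $A\in\mathbb R^{n\times d}$ of rank $d$.
- *Two-sided scaling:* $S=B^\top B$ with $B=D_1AD_2$, for a given invertible $A\in\mathbb R^{n\times n}$. Here $\kappa^*$ refers to scalings with entries in $[e^{-r},e^r]$, for a given $r\ge1$.

With a near-optimal scaling in hand, conjugate gradients (CG) solves the associated linear system with $O(\sqrt{\kappa^*})$ products per digit. Finding the scaling has been the more expensive task. Jambulapati et al. [17] compute near-optimal outer and inner scalings with $\widetilde O((\kappa^*)^{3/2})$ products, and ask whether $\widetilde O(\sqrt{\kappa^*})$ is possible. We show that it is.

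Our analysis resembles the way Zhang and Jiang [27], building on Curtis et al. [9], bound the operation complexity of Riemannian regularized Newton methods. They add a small, fixed quadratic regularization of size $\epsilon_H$ to the model, which caps each Krylov solve at $\widetilde O(\epsilon_H^{-1/2})$ steps. When the regularized model is still badly conditioned, the offending eigenvectors supply a descent direction. The total cost is the number of iterations times this cap.

In our methods, the regularization is fixed at about $1/\kappa^*$. Eigenvalues of the current scaled matrix below this level are never resolved, and their eigenspace tells us how to change the scaling. The work lies in showing that polylogarithmically many iterations suffice.

### 1.1 Main Results

**A trust region method for outer and two-sided scaling.** We construct a regularized condition number that is geodesically convex and whose Hessian is bounded in terms of its value. Its gradient can be estimated with $\widetilde O(\sqrt{\kappa^*})$ products, however ill conditioned the current matrix is. This gives operation complexities $\widetilde O(\sqrt{\kappa^*})$ for outer scaling and $\widetilde O(r^4\sqrt{\kappa^*})$ for two-sided scaling (Corollary 1).

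**A square-root bound for mixed packing-covering programs.** Let $P_i,C_i$ be positive semidefinite matrices, and suppose that some $w\ge0$ satisfies
$$
\sum_iw_iP_i\preceq I,\qquad I\preceq\sum_iw_iC_i\preceq\kappa I .
$$
We satisfy these constraints up to factors $1\pm\epsilon$ with $\widetilde O(\sqrt\kappa)$ products (Corollary 2). Inner scaling is a special case. The proof accelerates a subproblem whose packing constraint is enforced only to low accuracy. It then converts solutions for a few random vectors into a solution for their whole distribution.

**Linear systems at the rate of the best scaling.** The associated linear systems can be solved at the CG rate of the best scaling, up to logarithmic factors and, in the two-sided case, the dependence on $r$ (Corollary 3). In particular, adding arbitrary consistent equations to a well-conditioned system increases the number of products by only polylogarithmic factors.

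**A matching lower bound.** Approximating the best outer scaling within any constant factor requires $\Omega(\sqrt{\kappa^*})$ products (Theorem 4).

We assume exact real arithmetic. The hidden powers of $1/\epsilon$ and of the logarithms are large, and we make no claim of practical speed. The lower bound is proved for outer scaling only.

### 1.2 Related Work

**Table 1.** Guarantees for diagonal preconditioning, for fixed $\epsilon$ and without logarithmic factors.

| Work | Scaling | Condition number | Cost |
|---|---|---|---|
| Jacobi scaling [17, 26] | outer | $\min\{n\kappa^*,(\kappa^*)^2\}$ | reading the diagonal |
| Qu et al. [22] | all three | $(1+\epsilon)\kappa^*$ | interior point method |
| Jambulapati et al. [17] | outer, inner | $(1+\epsilon)\kappa^*$ | $(\kappa^*)^{3/2}$ products |
| **Corollary 3** | outer, inner | $(1+\epsilon)\kappa^*$ | $\sqrt{\kappa^*}$ products |
| **Corollary 3** | two-sided | $(1+\epsilon)\kappa^*$ | $r^4\sqrt{\kappa^*}$ products |

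Optimal scaling goes back to Forsythe and Straus [14], Bauer [4] and van der Sluis [26]. The bounds of [17] are the best ones known to us that are nearly linear in the input size. That paper also shows that Jacobi scaling can square the optimal condition number, so the standard bound for Jacobi-preconditioned CG is only $O(\kappa^*)$ products per digit.

Convexity of scaled norms and condition numbers appears in [6, 23], and geodesic convexity of preconditioning is developed in [11]. Box-shaped trust regions in logarithmic coordinates are used for matrix scaling in [8].

Width-independent solvers exist for packing semidefinite programs [1], and for mixed programs with diagonal covering constraints [15]. A width-independent solver for general mixed programs was announced in [16], but its authors later reported an error. The improvement to $\sqrt{\kappa^*}$ is discussed in [17] conditionally on a solver of that kind. Our proof does not need one.

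Several of our tools are borrowed. The outer loop of Section 4 is a Schatten-norm form of matrix multiplicative weights [2]. Section 5 uses smoothing in the spirit of Nesterov [21], the accelerated scheme of Tseng [25], and a spectral filter adapted from robust mean estimation [10, 12]. The conditioning argument of Section 6 is due to Braverman et al. [7]; see [20] for recent matrix-vector lower bounds for linear systems.

### Notation

We use the trace inner product $\langle\cdot,\cdot\rangle$ and write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_p$ for the operator, Frobenius and Schatten norms of a matrix. Inequalities between vectors are entrywise. The expression $a=e^{\pm\theta}b$ means $e^{-\theta}b\le a\le e^\theta b$. A *box* is a product of closed intervals. The notation $\widetilde O$ hides polynomials in $1/\epsilon$ and in the logarithms of $n,d,\kappa,r,1/\delta$, where $\delta$ is the failure probability.

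## 2 Preliminaries

For the scaling problems, a *product* is one multiplication of a vector by $K$, $A$ or $A^\top$. Our algorithms perform $\widetilde O(n+d)$ further operations per product. They also use the diagonal of $K$, the row norms of $A$, or the largest entry of $A$. For an explicit matrix, the running time is thus the operation complexity times the number of nonzeros, up to $\widetilde O(1)$ factors.

Quadratic forms are estimated by Gaussian sampling.

**Proposition 1 (Trace estimation [3]).** *Fix $M,\Sigma\succeq0$ and $\theta,\delta\in(0,1)$. Let $u_1,\dots,u_b$ be independent samples from $N(0,\Sigma)$, where $b$ is a sufficiently large absolute constant times $\theta^{-2}\log(2/\delta)$. With probability at least $1-\delta$,*
$$
\frac1b\sum_ju_j^\top Mu_j=e^{\pm\theta}\langle M,\Sigma\rangle .
$$

The next proposition converts a regularization level into a Krylov degree. Propositions 2–4 are proved in Appendix A.

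**Proposition 2 (Regularized filter).** *Let $\mu,\xi\in(0,1]$ and let $p\ge1$ be an integer. There is an explicit polynomial $\pi$ of degree $O(p\mu^{-1/2}\log(2p/(\mu\xi)))$ such that*
$$
\left|\pi(s)^2-\frac1{1+(s/\mu)^p}\right|\le\xi\qquad\text{for all }s\in[0,4].
$$

Until Corollary 3, we assume that an achievable target is known.

**Assumption 1.** We are given $\epsilon\in(0,1/50]$ and a number $\kappa\ge1$ such that some scaling has condition number at most $\kappa$.

Unless stated otherwise, a randomized step is run with failure probability $\delta$ divided by our bound on the number of such steps. We then argue on the event that all of them succeed.

## 3 A Trust Region Method for Outer and Two-Sided Scaling

Positive diagonal matrices form a flat Riemannian manifold whose geodesics are straight lines in logarithmic coordinates. For $z=(x,y)\in\mathbb R^{2n}$, put
$$
B(z)=e^{\operatorname{Diag}(x)/2}A\,e^{\operatorname{Diag}(y)/2},
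$$
and let $s_1(z)\ge\dots\ge s_n(z)$ be the eigenvalues of $B(z)^\top B(z)$.

We need a box $\mathcal B$ with sides of length at most $2R$, where $R\ge1$, that contains a point $z^*$ with every $s_j(z^*)\in[1/\kappa,1]$.

- For outer scaling, take $A=K^{1/2}$ and fix $x=0$. The diagonal entries of $B(z^*)^\top B(z^*)$ give $e^{y_i^*}K_{ii}\in[1/\kappa,1]$, so $R=O(\log2\kappa)$. This remains true if we know only that $K_{ii}\in[1/\kappa,\kappa]$. The square root of $K$ is never computed.
- For two-sided scaling, normalize $\max_{ij}|A_{ij}|=1$. Then $\|D_1AD_2\|\in[e^{-2r},ne^{2r}]$, so the centered box with $R=6r+2\log n$ works. The output may therefore have a somewhat wider range than $[e^{-r},e^r]$.

Let $p$ be the least even integer with $p\ge\epsilon^{-1}\log(32n)$ and $2^p\ge n(2+4pR)$. Fix the regularization level $\mu=e^{-\epsilon}/\kappa$ and define
$$
f(z)=\sum_jF(s_j(z)),\qquad F(s)=(e^{-\epsilon}s)^p+\log\bigl(1+(\mu/s)^p\bigr).
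$$
We have $f(z^*)\le2ne^{-p\epsilon}\le1/16$. Conversely,
$$
f(z)\le1/4\quad\Longrightarrow\quad\mu<s_j(z)<e^\epsilon\ \text{ for all }j. \tag{1}
$$
Differentiation gives
$$
\nabla_xf=\operatorname{diag}\chi(BB^\top),\quad \nabla_yf=\operatorname{diag}\chi(B^\top B),\quad \chi(s)=p(e^{-\epsilon}s)^p-\frac p{1+(s/\mu)^p}. \tag{2}
$$
Although $F$ blows up at zero, $\chi$ is nearly constant there. The gradient therefore does not require resolving the small eigenvalues.

**Proposition 3 (Convexity and model error).** *The function $f$ is convex. If $\|h\|_\infty\le1/(4p)$, then*
$$
f(z+h)\le f(z)+\langle\nabla f(z),h\rangle+10p^2\|h\|_\infty^2f(z).
$$

Write $\bar f_k=\max\{f(z_k),1/4\}$. We allow any gradient estimate $g_k$ that satisfies, on the coordinates not fixed by $\mathcal B$,
$$
\|g_k-\nabla f(z_k)\|_1\le\bar f_k/(16R). \tag{TC.G}
$$

> **Algorithm 1 (Trust region scaling).** Let $z_0$ be the lower corner of $\mathcal B$, and let $\beta=1/(320p^2R^2)$. For $k=0,1,\dots$:
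>
> 1. Obtain $g_k$ satisfying (TC.G).
> 2. Let $z_{k+1}$ minimize $\langle g_k,\cdot\rangle$ over the trust region $z_k+\beta(\mathcal B-z_k)$.

### 3.1 Iteration and Operation Complexity

**Lemma 1 (Minimal decrease).** *Every iteration satisfies $f(z_{k+1})\le(1-\beta/2)\bar f_k$.*

*Proof.* Write $z_{k+1}=z_k+\beta(v-z_k)$ with $v\in\mathcal B$. Since $\langle g_k,v-z^*\rangle\le0$, criterion (TC.G) gives $\langle\nabla f(z_k),v-z^*\rangle\le\bar f_k/8$. By convexity,
$$
\langle\nabla f(z_k),v-z_k\rangle\le f(z^*)-f(z_k)+\bar f_k/8 .
$$
The step has sup norm at most $2R\beta\le1/(4p)$, so the error term in Proposition 3 is at most $\beta\bar f_k/8$. Using $f(z^*)\le\bar f_k/4$, we obtain $f(z_{k+1})\le(1-\beta)f(z_k)+\beta\bar f_k/2$. ∎

**Theorem 1 (Iteration complexity of Algorithm 1).** *All iterates satisfy $s_1(z_k)\le4$. For $k\ge2(p+2)/\beta$, the matrix $B(z_k)^\top B(z_k)$ has condition number at most $e^{2\epsilon}\kappa$.*

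*Proof.* Since $0\le z^*-z_0\le2R$, we have $s_j(z_0)\in[e^{-4R}/\kappa,1]$. Hence $\bar f_0\le n(2+4pR)\le2^p$. By Lemma 1,
$$
\bar f_k\le\max\{(1-\beta/2)^k2^p,\ 1/4\}.
$$
The first claim follows from $(e^{-\epsilon}s_1)^p\le f$, and the second from (1). ∎

**Corollary 1 (Operation complexity of Algorithm 1).** *With probability at least $1-\delta$, a scaling with condition number at most $e^{2\epsilon}\kappa$ is found with $\widetilde O(\sqrt\kappa)$ products in the outer case and $\widetilde O(r^4\sqrt\kappa)$ products in the two-sided case.*

*Proof.* Take $\pi$ from Proposition 2 with $\xi=1/(512npR)$. For $S=BB^\top$ or $S=B^\top B$, estimate the $i$th diagonal entry in (2) by
$$
\frac pb\sum_{j=1}^b\Bigl[\bigl((e^{-\epsilon}S)^{p/2}u_j\bigr)_i^2-\bigl(\pi(S)u_j\bigr)_i^2\Bigr],\qquad u_j\sim N(0,I).
$$
By induction and Theorem 1, the spectrum of $S$ lies in $[0,4]$. Apply Proposition 1 to each of the two sums, with $\theta=1/(128pR)$.

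Since $u/(1+u)\le\log(1+u)$, the absolute values of the two terms of $\chi$ add up to at most $pF$. The total $\ell_1$ error is therefore at most $4\theta pf+4np\xi$, which implies (TC.G).

There are $\widetilde O(R^2)$ iterations. Each uses $b=\widetilde O(R^2)$ samples, and each sample costs $\widetilde O(\sqrt\kappa)$ products. In the outer case only $B^\top B$, a diagonal scaling of $K$, is applied. ∎

## 4 A Regularized Method for Inner Scaling

The convexity in Proposition 3 relies on $\log|\det B(z)|$ being affine, which has no analogue for row scalings of a tall matrix. We treat inner scaling as an instance of a more general problem.

**Assumption 2.** We are given positive semidefinite matrices $P_1,\dots,P_n$ of one order and $C_1,\dots,C_n$ of another, both at most $d$. Write $P(w)=\sum_iw_iP_i$, $C(w)=\sum_iw_iC_i$ and $\lambda=1/\kappa$. We assume that $\|C(w)\|\le\|P(w)\|$ for all $w\ge0$, and that some $w^*\ge0$ satisfies
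$$
P(w^*)\preceq I,\qquad C(w^*)\succeq\lambda I .
$$

A product now means applying $P(w)$ or $C(w)$ to a vector $v$, or computing all the numbers $v^\top P_iv$ or $v^\top C_iv$. Inner scaling is the case $P_i=C_i=a_ia_i^\top$, where $a_i^\top$ is the $i$th row of $A$. Each product then takes at most two multiplications by $A$ or $A^\top$.

The traces of the $P_i$ are taken as known. We discard indices with $P_i=0$ and rescale each remaining pair $(P_i,C_i)$ so that $\operatorname{tr}P_i=d$. Then $w^*\le\mathbf 1$. Set
$$
\zeta=\frac\epsilon{nd},\qquad J=\Bigl\lceil\log_2\frac{nd}{\lambda\epsilon}\Bigr\rceil,\qquad\theta=\frac\epsilon{8J}.
$$
From here on, $p\ge3$ is the least odd integer with $d^{1/p}\le e^\theta$. After raising the small entries of $w^*$ to $\zeta$, we have $w^*\in[\zeta,1]^n$ and $P(w^*)\preceq e^\epsilon I$.

We measure coverage through the regularized matrix
$$
H(w)=C(w)\bigl(C(w)+\lambda I\bigr)^{-1}.
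$$
It satisfies $0\preceq H(w)\preceq I$ and $H(w^*)\succeq I/2$. For a block of vectors $U$, the *model function* is
$$
m_U(w)=\langle U,H(w)U\rangle=\min_V\bigl\{\lambda^{-1}\langle V,C(w)V\rangle+\|V-U\|_F^2\bigr\}. \tag{3}
$$
The minimum is attained at $V=(I-H(w))U$.

A subproblem consists of a block $U$, a box $Q\subseteq[\zeta,1]^n$ serving as the trust region, and a level $\rho\in[1,2]$. The set $Q^\rho=\{w\in Q:P(w)\preceq\rho I\}$ is assumed nonempty. We ask for $\hat w\in Q$ with
$$
P(\hat w)\preceq e^{7\theta}\rho I, \tag{TC.P}
$$
$$
m_U(\hat w)\ge\max_{w\in Q^\rho}m_U(w)-\theta\|U\|_F^2. \tag{TC.M}
$$

**Assumption 3.** The subproblem solver depends on $U$ only through $U/\|U\|_F$ and always returns a point of $Q$. For each subproblem, it meets (TC.P) and (TC.M) with probability at least $1-\theta/(2nd)$.

Section 5 constructs such a solver. In the algorithm below, $\pi$ is the polynomial of Proposition 2 with exponent $1$, $\mu=\lambda$ and $\xi=\epsilon/2$. The sample sizes $b$ and $M$ are $\widetilde O(1)$ and are fixed in Lemma 2.

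> **Algorithm 2 (Regularized packing-covering method).** Let $S_0=(4p/\epsilon)I$ and $T=\lceil4p/\epsilon^2\rceil$. For $t=0,\dots,T-1$:
>
> 1. Let $Q_0=[\zeta,1]^n$.
> 2. For $j=0,\dots,J-1$:
>    - Draw $M$ independent blocks $U=S_t^{(p-1)/2}G$, where $G$ is standard Gaussian with $b$ columns.
>    - Solve the subproblem for each block, with box $Q_j$ and level $\rho_j=e^{\epsilon+8\theta j}$. Let $a$ be the average of the answers.
>    - Set $Q_{j+1}=\{w\in Q_j:\|w-a\|_\infty\le2^{-j-2}\}$.
> 3. Let $w_t$ be the lower corner of $Q_J$. Set $S_{t+1}=S_t+\pi(C(w_t))^2+\frac\epsilon2I$.
>
> Return $\bar w=\frac1T\sum_tw_t$.

### 4.1 Iteration Complexity

Fix $t$, and let $\Sigma=S_t^{p-1}/\operatorname{tr}S_t^{p-1}$ and $m_\Sigma(w)=\langle\Sigma,H(w)\rangle\in[0,1]$.

A single answer $\hat w$ may be fitted to its own block and have a poor value of $m_\Sigma$. We show that its *expectation* has a good value. A few samples do not determine this expectation, but they locate it well enough to halve the trust region.

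**Lemma 2 (Shrinking the trust region).** *Condition on the history before step $j$, and fix $w\in Q_j^{\rho_j}$. With probability at least $1-\delta/(TJ)$, there is $w'\in Q_{j+1}^{\rho_{j+1}}$ with $m_\Sigma(w')\ge m_\Sigma(w)-4\theta$.*

*Proof.* By scale invariance, we may take the columns of $U$ to have law $N(0,\Sigma/b)$. Let $\hat w$ be the answer for one block, and define the deterministic point $w'=\mathbb E\hat w\in Q_j$. We always have $\|P(\hat w)\|\le nd$, so Assumption 3 gives
$$
\|P(w')\|\le e^{7\theta}\rho_j+\theta/2\le\rho_{j+1}.
$$

Let $V'=(I-H(w'))U$, and define
$$
\Lambda(v)=\lambda^{-1}\sum_iv_i\,\mathbb E\langle V',C_iV'\rangle+\mathbb E\|V'-U\|_F^2 .
$$
This function is deterministic, affine, and nonnegative for $v\ge0$. Hence $\mathbb E\Lambda(\hat w)=\Lambda(w')=m_\Sigma(w')$.

The $n+3$ quantities $\langle V',C_iV'\rangle$, $\|V'-U\|_F^2$, $m_U(w)$ and $\|U\|_F^2$ are fixed positive semidefinite forms in $U$. Take $b=O(\theta^{-2}\log(n/\theta))$ in Proposition 1; this choice does not depend on the forms. With probability at least $1-\theta$, all of them are within a factor $e^{\pm\theta}$ of their means and (TC.M) holds. On this event, using $V'$ as a candidate in (3) gives
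$$
e^{-\theta}m_\Sigma(w)-\theta e^\theta\le m_U(\hat w)\le e^\theta\Lambda(\hat w).
$$
So $\Lambda(\hat w)\ge m_\Sigma(w)-3\theta$ with probability at least $1-\theta$, and $\Lambda(\hat w)\ge0$ always. Taking expectations gives $m_\Sigma(w')\ge m_\Sigma(w)-4\theta$.

Finally, the sides of $Q_j$ have length at most $2^{-j}$. By Hoeffding's inequality, $M=O(\log(nTJ/\delta))$ samples give $\|a-w'\|_\infty\le2^{-j-2}$ with the stated probability. Then $w'\in Q_{j+1}$. ∎

**Theorem 2 (Iteration complexity of Algorithm 2).** *Under Assumptions 2 and 3, Algorithm 2 solves $\widetilde O(1)$ subproblems. With probability at least $1-\delta$, it returns $\bar w>0$ with*
$$
P(\bar w)\preceq e^{2\epsilon}I,\qquad C(\bar w)\succeq(1-24\epsilon)\lambda I .
$$

*Proof.* The number of subproblems is $TJM=\widetilde O(1)$.

Fix $t$ and apply Lemma 2 repeatedly, starting from $w^*$. We obtain $w'\in Q_J$ with $P(w')\preceq e^{2\epsilon}I$ and $m_\Sigma(w')\ge(1-\epsilon)/2$. Since $0\le w'-w_t\le2^{-J}$, we have $P(w_t)\preceq e^{2\epsilon}I$ and $\|C(w')-C(w_t)\|\le\lambda\epsilon$. The resolvent identity then gives $\|H(w')-H(w_t)\|\le\epsilon$. By Proposition 2, the increment $E_t=S_{t+1}-S_t$ therefore satisfies
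$$
I-H(w_t)\preceq E_t\preceq2I,\qquad\langle\Sigma,E_t\rangle\le\tfrac12+3\epsilon .
$$

Expand $\operatorname{tr}(S_t+E_t)^p$ into words. By Hölder's inequality and $S_t\succeq(4p/\epsilon)I$, a word with $j\ge2$ factors $E_t$ has trace at most
$$
2^j\operatorname{tr}S_t^{p-j}\le2^j\bigl(\epsilon/(4p)\bigr)^{j-1}\operatorname{tr}S_t^{p-1}.
$$
There are at most $p^j/2$ such words. Summed over $j\ge2$, they contribute at most $\epsilon p\operatorname{tr}S_t^{p-1}$. Hence
$$
\operatorname{tr}S_{t+1}^p\le\operatorname{tr}S_t^p+p(\tfrac12+4\epsilon)\operatorname{tr}S_t^{p-1}\le\operatorname{tr}\bigl(S_t+(\tfrac12+4\epsilon)I\bigr)^p .
$$
The triangle inequality and $d^{1/p}\le1+\epsilon$ now give
$$
\|S_T\|_p/T\le(1+\epsilon)(\tfrac12+5\epsilon)\le\tfrac12+6\epsilon .
$$
By operator convexity of the inverse,
$$
\lambda(C(\bar w)+\lambda I)^{-1}\preceq\frac1T\sum_t(I-H(w_t))\preceq(\tfrac12+6\epsilon)I .
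$$
Thus $C(\bar w)\succeq\frac{1-12\epsilon}{1+12\epsilon}\lambda I$. The packing bound follows by averaging. ∎

## 5 Subproblem Solver and Operation Complexity

For fixed weights, (3) is a quadratic problem with condition number $O(\kappa)$, so it takes $\widetilde O(\sqrt\kappa)$ accelerated steps. We must optimize the weights within the same budget. Accelerated methods accumulate oracle errors, and we can afford to enforce the packing constraint only to accuracy $\theta$. We deal with this by attaching a *price* to each weight and carrying the prices from step to step. The coarse error then affects only the packing level.

Throughout this section we fix a subproblem, with $Q=\prod_i[l_i,u_i]$ and $\|U\|_F=1$. Since $Q^\rho$ is nonempty, $P(l)\preceq\rho I$.

### 5.1 Regularization of Order $1+\gamma$

Let $\gamma=\theta/\log(1/\zeta)$, $q=1+1/\gamma$ and $\omega(s)=s^{1+\gamma}$, applied entrywise to vectors. On $[\zeta,1]$ we have $e^{-\theta}s\le\omega(s)\le s$. For values $c\ge0$ and prices $y>0$ in $\mathbb R^n$, define
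$$
\Psi(c,y)=\max_{w\in Q}\ \langle c,w\rangle-\langle y,\omega(w)\rangle .
$$
The maximizer $w(c,y)$ is unique. Its $i$th entry is $(c_i/((1+\gamma)y_i))^{1/\gamma}$, clipped to $[l_i,u_i]$. Consequently:

- $\Psi$ is convex in $y$, with gradient $-\omega(w(c,y))$.
- The entry $\omega(w_i(c,y))$ is nonincreasing in $y_i$.
- Changing $y_i$ by a factor $e^{\pm\theta/q}$ changes $\omega(w_i(c,y))$ by a factor $e^{\pm\theta}$.

Write $c(V)=(\langle V,C_iV\rangle)_i$. At fixed prices, $\Psi(c(V),y)$ may have very large curvature in $V$. A price increase of second order in the step compensates for it.

**Proposition 4 (Model error with a price increase).** *Let $V,D$ be blocks, $y>0$ and $w=w(c(V),y)$. Then*
$$
\Psi\Bigl(c(V+D),\,y+\frac{10}\gamma c(D)\Bigr)\le\Psi(c(V),y)+2\langle C(w)V,D\rangle+\frac4\gamma\langle D,C(w)D\rangle .
$$

### 5.2 Pricing Oracle

The oracle raises the prices until the maximizing weights nearly satisfy the packing constraint. It also ensures that the increase costs a feasible point no more than it costs these weights, up to a tolerance $\xi$. This tolerance enters the complexity only through its logarithm.

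**Lemma 3 (Pricing oracle).** *Given $c\ge0$, $\xi\in(0,1)$ and $y^0\ge\xi\mathbf 1$, one can compute $y\ge y^0$ such that, with probability at least $1-\delta$, the weights $w=w(c,y)$ satisfy*
$$
P(w)\preceq e^{7\theta}\rho I,\qquad\langle y-y^0,v-\omega(w)\rangle\le2\xi\quad\text{for all }v\in Q^\rho. \tag{4}
$$
*The number of products is $\widetilde O(1)$ times a polynomial in $\log(2+\|c\|_1/\xi)$.*

*Proof.* For $Z\succeq0$, put $y(Z)=y^0+(\langle P_i,Z\rangle)_i$ and
$$
N(Z)=P\bigl(\omega(w(c,y(Z)))\bigr),\qquad\Phi(Z)=\Psi(c,y(Z))+e^{2\theta}\rho\operatorname{tr}Z .
$$
The function $\Phi$ is convex, with gradient $e^{2\theta}\rho I-N(Z)$. The map $N$ is nonincreasing in the semidefinite order.

Testing $\Psi$ with the point $l$ gives $\Phi(Z)\ge2\theta\operatorname{tr}Z-\langle y^0,\omega(l)\rangle$. Also $\Phi(0)\le\|c\|_1-\langle y^0,\omega(l)\rangle$. Therefore
$$
\Phi(Z)\le\Phi(0)\quad\Longrightarrow\quad\operatorname{tr}Z\le\bar\tau:=\|c\|_1/(2\theta). \tag{5}
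$$

*The procedure.* Start from $Z=0$. In each round let $N=N(Z)$, draw a standard Gaussian block $G$ with $\widetilde O(1)$ columns, and let $\Gamma$ be $N^{(p-1)/2}GG^\top N^{(p-1)/2}$ normalized to trace one. By Proposition 1,
$$
\langle P_i,\Gamma\rangle=e^{\pm\theta/4}\langle P_i,\Gamma^\circ\rangle\ \text{ for all }i,\qquad\Gamma^\circ=N^{p-1}/\operatorname{tr}N^{p-1}. \tag{6}
$$
Then take the first of the following actions that applies.

- *Raise.* If $\langle N,\Gamma\rangle>e^{4\theta}\rho$, scan $t_j=\frac{\xi\theta}{qd}e^{j\theta/q}$ for $j=0,1,\dots$ until $\langle N(Z+t_j\Gamma),\Gamma\rangle\le e^{-\theta}\langle N,\Gamma\rangle$. Replace $Z$ by $Z+t_j\Gamma$.
- *Shrink.* If $\operatorname{tr}Z>\xi$ and $\langle N,Z\rangle<\rho\operatorname{tr}Z$, replace $Z$ by $e^{-\theta/q}Z$.
- *Stop.* Return $y(Z)$.

Only $y(Z)$ and $\operatorname{tr}Z$ are stored. Once the numbers $\langle P_i,\Gamma\rangle$ are known, each test takes $O(n)$ operations.

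*Correctness.* In a round without a raise, Hölder's inequality and (6) give
$$
\|N\|\le d^{1/p}\langle N,\Gamma^\circ\rangle\le e^{6\theta}\rho\le3. \tag{7}
$$
Since $w\le e^\theta\omega(w)$, this proves the first part of (4). For $v\in Q^\rho$,
$$
\langle y-y^0,v-\omega(w)\rangle=\langle Z,P(v)-N\rangle\le\rho\operatorname{tr}Z-\langle N,Z\rangle .
$$
The right side is at most $2\xi$ when the procedure stops.

*Counting raises.* From $0$ to $t_0$, and from $t_j$ to $t_{j+1}$, each price grows by a factor of at most $e^{\theta/q}$. Thus, on the entire scanned segment,
$$
\langle N(Z+t\Gamma),\Gamma\rangle\ge e^{-2\theta}\langle N,\Gamma\rangle>e^{2\theta}\rho .
$$
So $\Phi$ decreases along this segment. We show below that shrinks decrease $\Phi$ too. By (5), the scan ends at some $t_j\le\bar\tau$, which bounds its length.

Let $N'\preceq N$ be the matrix after the raise, with orthonormal eigenvectors $v_k$ and eigenvalues $\nu_k$. Jensen's inequality gives $v_k^\top N^{p-1}v_k\ge\nu_k^{p-1}$. Using (6) twice,
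$$
\operatorname{tr}(N')^p\le\operatorname{tr}(N'N^{p-1})\le e^{-\theta/2}\operatorname{tr}N^p .
$$
Before any raise, $1\le\operatorname{tr}N^p\le(nd)^p$. So there are $O(p\theta^{-1}\log(2nd))$ consecutive raises at most.

*Counting shrinks.* Along a shrink, $N(\cdot)$ stays below $e^\theta N(Z)$. Hence $\Phi$ decreases by at least
$$
(1-e^{-\theta/q})(e^{2\theta}-e^\theta)\rho\operatorname{tr}Z\ge\frac{\theta^2}{2q}\operatorname{tr}Z .
$$
Let $Z_1,Z_2,\dots$ be the points at which shrinks occur, and let $\tau_k=\operatorname{tr}Z_k\in(\xi,\bar\tau]$. By (7), $\|\nabla\Phi(Z_k)\|\le3$. For $i<j$, convexity gives
$$
\frac{\theta^2}{2q}\sum_{i\le k<j}\tau_k\le\Phi(Z_i)-\Phi(Z_j)\le\langle\nabla\Phi(Z_i),Z_i-Z_j\rangle\le3(\tau_i+\tau_j).
$$
Suppose that $2h+1$ shrinks occur. Let $\sigma_s$ be the sum of $\tau_k$ over $|k-h-1|\le s$. Taking $i=h-s$ and $j=h+s+2$ above yields $\sigma_{s+1}\ge(1+\theta^2/(6q))\sigma_s$ for $0\le s<h$. Therefore
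$$
\bigl(1+\theta^2/(6q)\bigr)^h\xi\le(2h+1)\bar\tau .
$$
This gives $h=O\bigl(q\theta^{-2}\log(q\theta^{-2}(2+\bar\tau/\xi))\bigr)$. Each round uses $\widetilde O(1)$ products, which completes the proof. ∎

### 5.3 Accelerated Subproblem Solver

Set
$$
L=32/\gamma,\qquad k_{\max}=\bigl\lceil\sqrt{8L/(\lambda\theta)}\bigr\rceil,\qquad\xi=\lambda\theta/(6nk_{\max}).
$$
Let $\alpha_0=1$, and define $\alpha_k\in(0,1)$ by $(1-\alpha_k)/\alpha_k^2=1/\alpha_{k-1}^2$. This standard sequence is decreasing, with $\frac1{k+1}\le\alpha_k\le\frac2{k+2}$ and $\sum_{j\le k}\alpha_j^{-1}=\alpha_k^{-2}$.

> **Algorithm 3 (Subproblem solver).** Let $V_0=X_0=U$ and $y_0=\xi\mathbf 1$. For $k=0,\dots,k_{\max}-1$, with $\alpha=\alpha_k$:
>
> 1. Set $\bar V=(1-\alpha)V_k+\alpha X_k$.
> 2. Call the pricing oracle with $c=c(\bar V)$ and $y^0=(1-\alpha)y_k+\xi\mathbf 1$. Let $y$ be its answer, and let $w^k=w(c,y)$.
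> 3. Set $X_{k+1}=\arg\min_X\ 2\langle C(w^k)\bar V,X\rangle+\lambda\|X-U\|_F^2+L\alpha\|X-X_k\|_F^2$.
> 4. Set $V_{k+1}=(1-\alpha)V_k+\alpha X_{k+1}$ and $y_{k+1}=y+\frac{10}\gamma c(V_{k+1}-\bar V)$.
>
> Return the last of the averages $\hat w^k=\alpha_k^2\sum_{j\le k}w^j/\alpha_j$.

Step 3 has a closed form. Each oracle call is given failure probability $\theta/(2ndk_{\max})$. If the operation budget of Theorem 3 is exceeded, the solver returns $l$.

**Theorem 3 (Operation complexity of the subproblem).** *Algorithm 3 satisfies Assumption 3. For a block with $\widetilde O(1)$ columns, it uses $\widetilde O(\sqrt\kappa)$ products.*

*Proof.* Suppose that all oracle calls succeed. The output is a convex combination of the $w^k$, so (TC.P) follows from (4).

Fix $v\in Q^\rho$ and define
$$
\mathcal E_k=\Psi(c(V_k),y_k)+\langle y_k,v\rangle+\lambda\|V_k-U\|_F^2 .
$$
Testing $\Psi$ with $v$ and using $\omega(v)\le v$ gives $\mathcal E_k\ge\lambda m_U(v)\ge0$.

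Consider step $k$. Write $w=w^k$ and $D=V_{k+1}-\bar V=\alpha(X_{k+1}-X_k)$. Define the affine minorant
$$
\ell(V)=2\langle C(w)\bar V,V\rangle-\langle\bar V,C(w)\bar V\rangle\le\langle V,C(w)V\rangle .
$$
Since $\|C(w)\|\le3$ and $\|C(v)\|\le2$, Proposition 4 gives
$$
\Psi(c(V_{k+1}),y_{k+1})+\langle y_{k+1},v\rangle\le\ell(V_{k+1})+\langle y,v-\omega(w)\rangle+L\|D\|_F^2 .
$$
By (4) and the choice of $y^0$,
$$
\langle y,v-\omega(w)\rangle\le(1-\alpha)\langle y_k,v-\omega(w)\rangle+3n\xi .
$$
By the definition of $\Psi$,
$$
\ell(V_k)-\langle y_k,\omega(w)\rangle\le\Psi(c(V_k),y_k).
$$
Combining these three inequalities with convexity of $\|\cdot-U\|_F^2$ yields
$$
\mathcal E_{k+1}\le(1-\alpha)\mathcal E_k+\alpha\bigl[\ell(X_{k+1})+\lambda\|X_{k+1}-U\|_F^2+L\alpha\|X_{k+1}-X_k\|_F^2\bigr]+3n\xi .
$$
The bracket is the strongly convex function minimized in step 3, up to a constant. Hence, for every $X$,
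$$
\begin{aligned}
\mathcal E_{k+1}\le{}&(1-\alpha)\mathcal E_k+\alpha\bigl[\langle X,C(w)X\rangle+\lambda\|X-U\|_F^2\bigr]\\
&+L\alpha^2\bigl(\|X-X_k\|_F^2-\|X-X_{k+1}\|_F^2\bigr)+3n\xi .
\end{aligned}
$$
Divide by $\alpha_k^2$ and telescope. Since $3n\xi k_{\max}=\lambda\theta/2$, we obtain
$$
\mathcal E_{k+1}+L\alpha_k^2\|X-X_{k+1}\|_F^2\le\langle X,C(\hat w^k)X\rangle+(\lambda+L\alpha_k^2)\|X-U\|_F^2+\frac{\lambda\theta}2. \tag{8}
$$

At the last step, $L\alpha_k^2\le\lambda\theta/2$. Choose $X=(I-H(\hat w^k))U$, for which $\|X-U\|_F\le1$. Then (8) gives $\lambda m_U(v)\le\lambda m_U(\hat w^k)+\lambda\theta$, which is (TC.M).

It remains to bound the inputs to the oracle. Taking $X=0$ in (8) shows that $\|X_{k+1}\|_F^2\le1+2\lambda k_{\max}^2/L=O(1/\theta)$. Each $\bar V$ is a convex combination of the $X_j$ computed so far, so $\|c(\bar V)\|_1=O(nd/\theta)$. Each of the $k_{\max}=\widetilde O(\sqrt\kappa)$ steps therefore costs $\widetilde O(1)$ products. ∎

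### 5.4 Operation Complexity of Scaling

**Corollary 2 (Mixed programs and inner scaling).** *Let $P_i,C_i\succeq0$, and suppose that some $w^*\ge0$ satisfies $P(w^*)\preceq I$ and $I\preceq C(w^*)\preceq\kappa I$. With probability at least $1-\delta$ and $\widetilde O(\sqrt\kappa)$ products, one finds $w\ge0$ with*
$$
P(w)\preceq(1+\epsilon)I,\qquad(1-\epsilon)I\preceq C(w)\preceq(1+\epsilon)\kappa I .
$$
*Under Assumption 1, an inner scaling with condition number at most $(1+\epsilon)\kappa$ is found at the same cost.*

*Proof.* The pairs $(P_i\oplus\kappa^{-1}C_i,\ \kappa^{-1}C_i)$ satisfy Assumption 2. So do the pairs $(a_ia_i^\top,a_ia_i^\top)$ of the inner scaling problem. Apply Theorems 2 and 3 with $\epsilon$ reduced by a constant factor. Drawing a block in Algorithm 2 takes $O(bpT\deg\pi)=\widetilde O(\sqrt\kappa)$ products, and only $\widetilde O(1)$ blocks are drawn. ∎

**Corollary 3 (Optimal scaling and linear systems).** *Without knowledge of $\kappa^*$, an outer or inner scaling with condition number at most $(1+\epsilon)\kappa^*$ is found with $\widetilde O(\sqrt{\kappa^*})$ products, with probability at least $1-\delta$. The system $Kx=g$, or a consistent system $Ax=g$, is solved to relative error $\eta$ with a total of*
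$$
\widetilde O(\sqrt{\kappa^*})+O\bigl(\sqrt{\kappa^*}\log(1/\eta)\bigr)
$$
*products. The error is measured in the $K$-norm and the Euclidean norm, respectively. For two-sided scaling the same holds, with the $\widetilde O$ terms multiplied by $r^4$.*

*Proof.* Try $\kappa=(1+\epsilon)^j$ for $j=0,1,\dots$. Run the algorithm of Corollary 1 or 2 within its budget, and test the resulting matrix $S$ as follows.

Randomized Lanczos estimates the top eigenvalue of a positive semidefinite matrix to relative error $\nu$ in $O(\nu^{-1/2}\log(n/\delta))$ steps [19]. Apply it to $S$ with $\nu=\epsilon$, obtaining $\hat s$, and then to $2\hat sI-S$ with $\nu=\epsilon/\kappa$. This gives a test that accepts whenever $\operatorname{cond}(S)\le e^{2\epsilon}\kappa$, and accepts only if $\operatorname{cond}(S)\le(1+O(\epsilon))\kappa$.

The search ends no later than the first guess above $\kappa^*$, and the costs form a geometric series. Give the $j$th trial failure probability $\delta/(j+2)^2$, and reduce $\epsilon$ by a constant factor.

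For the linear systems, run CG on the scaled system or its normal equations. Changing norms adds $O(\sqrt{\kappa^*}\log(2\kappa^*))$ steps, and a further $O(R\sqrt{\kappa^*})$ in the two-sided case. ∎

**Remark 1 (Semi-random systems).** In the semi-random model of [17], an adversary appends arbitrary consistent equations to a system with matrix $A_0$. Then $\kappa^*\le\operatorname{cond}(A_0^\top A_0)$. Corollary 3 matches, up to logarithmic factors, the worst-case number of products that CG needs on the original system, without knowing which rows belong to it.

## 6 A Lower Bound on the Operation Complexity

For outer scaling, Corollary 1 needs only products and the promise $K_{ii}\in[1/\kappa,\kappa]$. We show that its exponent is optimal in this model, using two published facts.

- By Kashin's theorem [18], there is an absolute $c_0>0$ such that, for every $m$, some $E_0\in\mathbb R^{2m\times m}$ with orthonormal columns satisfies $\|E_0v\|_1\ge c_0\sqrt m\|v\|_2$ for all $v$.
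- For an $m\times m$ standard Gaussian matrix $G$, as $m\to\infty$, we have $\|G\|^2/m\to4$ in probability and $\Pr(\sqrt m\,\sigma_{\min}(G)>t)\to e^{-t-t^2/2}$ [13]. The limiting density is at most $1$.

**Theorem 4 (Lower bound for outer scaling).** *Fix $\alpha\ge1$ and let $\kappa$ be sufficiently large. Consider a randomized algorithm that accesses $K$ only through products. Suppose that, with probability at least $2/3$, it returns a scaling with condition number at most $\alpha\kappa$ whenever some scaling achieves $\kappa$ and all $K_{ii}\in[1/\kappa,\kappa]$. Then it makes $\Omega_\alpha(\sqrt\kappa)$ products in the worst case, already in dimension $O(\sqrt\kappa)$.*

*Proof.* Let $k$ be a large even constant depending on $\alpha$. Let $m$ be the largest even integer with $14400m^2k^2\le\kappa$. Stack $E_0/\sqrt2$ on top of $-E_0/\sqrt2$ to obtain $E\in\mathbb R^{4m\times m}$. This matrix has orthonormal columns, satisfies the same $\ell_1$ bound, and has $E^\top\mathbf 1=0$.

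For independent standard Gaussian $m\times m$ matrices $G_1,\dots,G_k$, define
$$
K_j=\frac1mEG_j^\top G_jE^\top+I-EE^\top,\qquad K=\bigoplus_{j=1}^kK_j+\frac1m\mathbf 1\mathbf 1^\top .
$$
Write $t_j=\sqrt m\,\sigma_{\min}(G_j)$ and $\lambda_j=t_j^2/m^2$.

*A good scaling exists.* With probability tending to one, $\|K_j\|\le5$ and $\lambda_j\le1$ for all $j$. In that case $K_{ii}\in[1/m,6]$. The choice $D^2=\bigoplus_j\lambda_j^{-1}I$ gives
$$
I\preceq DKD\preceq9m^2\Bigl(\sum_jt_j^{-2}\Bigr)I .
$$
Under the limiting law, $\Pr(\min_jt_j<1/(40k))\le1/40$ and $\mathbb E[t_j^{-2};\,t_j\ge1/(40k)]\le40k$. By Markov's inequality, $\sum_jt_j^{-2}\le1600k^2$ with limiting probability at least $0.95$. So for large $\kappa$, both promises hold with probability at least $0.9$.

*A good scaling must favor the worst block.* Normalize any scaling by $\operatorname{tr}D^2=m$. The rank-one term gives $\lambda_{\max}(DKD)\ge1$. Let $x_j$ be the fraction of $\operatorname{tr}D^2$ that lies in block $j$.

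Let $u$ be supported on that block and equal to $Ev$ there, where $v$ is a unit right singular vector for $\sigma_{\min}(G_j)$. Then $u^\top Ku=\lambda_j$. By Cauchy–Schwarz, $u^\top D^{-2}u\ge\|u\|_1^2/(mx_j)\ge c_0^2/x_j$. Hence
$$
\operatorname{cond}(DKD)\ge\frac{c_0^2m^2}{x_jt_j^2}\qquad\text{for every }j. \tag{9}
$$

*The worst block is hidden.* Suppose the algorithm makes at most $m/2$ products, and fix its random seed. One product with $K$ can be answered by revealing, for each $j$, a vector $G_jv$ and then $G_j^\top(G_jv)$. By revealing more if necessary, we may assume that the vectors $v$ for block $j$ span a space $\mathcal V_j$ of dimension $m/2$. Put $\mathcal U_j=G_j\mathcal V_j$.

These are adaptively chosen linear measurements of Gaussian matrices. They reveal exactly $G_j$ on $\mathcal V_j$ and $G_j^\top$ on $\mathcal U_j$. Given the transcript, the compressions $\tilde G_j:\mathcal V_j^\perp\to\mathcal U_j^\perp$ are therefore independent standard Gaussian matrices of order $m/2$. In adapted bases $G_j$ is block triangular, so $\tilde G_j^{-1}$ is a block of $G_j^{-1}$. Thus $\sigma_{\min}(G_j)\le\sigma_{\min}(\tilde G_j)$.

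The output is determined by the transcript, and at least $k/2$ blocks have $x_j\le2/k$. With limiting probability at least $1-e^{-3}$, one of these has $\sqrt{m/2}\,\sigma_{\min}(\tilde G_j)\le6/k$, and so $t_j^2\le72/k^2$. For large $\kappa$, inequality (9) then gives, with probability at least $0.9$,
$$
\operatorname{cond}(DKD)\ge c_0^2m^2k^3/144 .
$$
Since $\kappa\le28800m^2k^2$ for large $\kappa$, this exceeds $\alpha\kappa$ once $k$ is a large enough multiple of $\alpha$.

So with probability at least $0.8$, the promises hold and the algorithm fails, which is a contradiction. The algorithm thus needs more than $m/2=\Omega_\alpha(\sqrt\kappa)$ products. The dimension is $4mk=O(\sqrt\kappa)$. ∎

## Appendix A. Proofs of Propositions

### A.1 Proof of Proposition 2

Consider $g(\sigma)=(1+(\sigma^2/\mu)^p)^{-1/2}$ on the strip $|\operatorname{Im}\sigma|\le a:=\sqrt\mu/(4p)$.

If $|\sigma|\le\sqrt\mu/2$, then $|\sigma^2/\mu|^p\le1/4$. Otherwise, $\sigma$ or $-\sigma$ has argument at most $\pi/(4p)$ in absolute value, so $\operatorname{Re}\sigma^{2p}\ge0$. In both cases $\operatorname{Re}(1+(\sigma^2/\mu)^p)\ge3/4$. Thus $g$ is analytic and bounded by $2$ on the strip.

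The strip contains the Bernstein ellipse of $[-2,2]$ with parameter $\varrho=1+a/2$. By [24, Theorem 8.2], the Chebyshev interpolant of degree $k$ has uniform error at most $8\varrho^{-k}/(\varrho-1)$ on $[-2,2]$. Choose $k$ so that this is at most $\xi/3$. The interpolant is even, so it is a polynomial in $s=\sigma^2$. Since $0<g\le1$ on the real line, squaring gives the claim. The coefficients are obtained by one fast Fourier transform. ∎

### A.2 Proof of Proposition 3

Let $\phi(t)=F(e^t)$ and $t_j=\log s_j$. The inequality $u/(1+u)\le\log(1+u)$ gives
$$
|\phi'|\le p\phi,\qquad0\le\phi''\le p^2\phi. \tag{10}
$$

*Convexity.* Let $z$ be the midpoint of $z'$ and $z''$. The matrix $B(z)^\top B(z)$ is diagonally similar to $B(z')^\top B(z'')$. The Weyl and Horn product inequalities [5, Chapters II–III] therefore give
$$
\sum_{j\le k}t_j(z)\le\frac12\sum_{j\le k}\bigl(t_j(z')+t_j(z'')\bigr)
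$$
for all $k$. Equality holds at $k=n$, by taking determinants. Karamata's inequality and convexity of $\phi$ give $f(z)\le(f(z')+f(z''))/2$. Since $f$ is smooth, it is convex.

*Second derivatives.* First let $h$ move only $y$, so that $f(z+\tau h)=\operatorname{tr}F(Be^{\tau\operatorname{Diag}(h)}B^\top)$. Let $\tilde H$ be $\operatorname{Diag}(h)$ written in the right singular basis of $B$, and abbreviate $\phi_j=\phi(t_j)$ and $\phi_j'=\phi'(t_j)$. The divided-difference formula for a trace function gives
$$
\begin{aligned}
\nabla^2f[h,h]&=\sum_j\phi_j'(\tilde H^2)_{jj}+\sum_{j,k}\tilde H_{jk}^2\,s_js_k\frac{F'(s_j)-F'(s_k)}{s_j-s_k}\\
&=\sum_{j,k}\tilde H_{jk}^2\,\frac{\phi_j'-\phi_k'}2\coth\frac{t_j-t_k}2,
\end{aligned}
$$
with limits taken when $s_j=s_k$.

For $u>0$ we have $\coth u\le1+1/u$. Between $t_j$ and $t_k$, convexity and (10) give $\phi''\le p^2(\phi_j+\phi_k)$. So the coefficient of $\tilde H_{jk}^2$ is at most $(p/2+p^2)(\phi_j+\phi_k)$. It follows that $\nabla^2f[h,h]\le3p^2\|h\|_\infty^2f$.

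The same bound holds if $h$ moves only $x$. Since $\nabla^2f\succeq0$, every direction satisfies $\nabla^2f[h,h]\le12p^2\|h\|_\infty^2f$.

Along a step $h$, each $t_j$ moves by at most $2\|h\|_\infty\le1/(2p)$. By (10), $f$ stays below $e^{1/2}f(z)$ on this segment. Taylor's theorem and $6e^{1/2}<10$ complete the proof. ∎

### A.3 Proof of Proposition 4

Both sides are sums over coordinates, so we fix $i$ and drop the index. Write
$$
c=\langle V,C_iV\rangle,\qquad b=\langle V,C_iD\rangle,\qquad a=\langle D,C_iD\rangle,
$$
so that $|b|\le\sqrt{ca}$. The function $\psi(s)=cs-y\omega(s)$ is maximized over $[l,u]$ at $w$. Fix $s\in[l,u]$ and put $\bar s=\max\{s,w\}$.

For $t$ between $s$ and $w$, we have $\omega''(t)=\gamma\omega'(t)/t\ge\gamma\omega'(w)/(2\bar s)$. Optimality of $w$ gives $\psi'(w)(w-s)\ge0$. Hence
$$
\psi(w)-\psi(s)\ge|\psi'(w)|\,|s-w|+\frac{\gamma y\omega'(w)}{4\bar s}(s-w)^2\ge\frac{\gamma c}{4\bar s}(s-w)^2 .
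$$
The last step uses $|s-w|\le\bar s$ and $|\psi'(w)|+y\omega'(w)\ge c$.

By the inequality of arithmetic and geometric means,
$$
2(s-w)b-\frac{\gamma c}{4\bar s}(s-w)^2\le\frac{4\bar s}\gamma a\le\frac4\gamma(s+w)a .
$$
Since $\omega(s)\ge s/2$, the last two displays give
$$
s(c+2b+a)-\Bigl(y+\frac{10}\gamma a\Bigr)\omega(s)\le\psi(w)+2wb+\frac4\gamma wa+\Bigl(1+\frac4\gamma-\frac5\gamma\Bigr)sa .
$$
The final term is nonpositive because $\gamma\le1$. Maximizing over $s$ and summing over $i$ proves the proposition. ∎
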